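\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{setup}[thm]{Setup}
\newcommand{\restatedname}{}
\newtheorem*{restatedthm}{\restatedname}
\newenvironment{restate}[1]{\renewcommand{\restatedname}{#1}\begin{restatedthm}}{\end{restatedthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\bary}{bar}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

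\title[A uniform gap for the Cartan invariant]{A uniform gap for the Cartan invariant of representations and measurable cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Milnor--Wood inequality for lattices in $\PU(n,1)$, $n\ge2$, has a gap which is the same for all lattices. There is $\varepsilon_n>0$ such that the Cartan invariant of a representation, or of an ergodic square-integrable cocycle, with values in $\PU(m,1)$, $m\le 2n-2$, has absolute value either equal to $1$ or at most $1-\varepsilon_n$. As an application, a map between closed complex hyperbolic $n$-manifolds is homotopic to a covering unless it loses a fixed fraction of the volume.
\end{abstract}

\maketitle

\section{Introduction}

Many rigidity theorems for lattices consist of a sharp inequality and a description of its equality case. For a torsion-free lattice $\Gamma\le\PU(n,1)$ and a representation $\rho\colon\Gamma\to\PU(m,1)$, the relevant number is the \emph{Cartan invariant}, or normalized Toledo invariant. If the quotient $M$ of the complex ball $\B^n$ by $\Gamma$ is compact, it is given by
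\[
i_\rho=\frac{\int_M f^*\omega_m\wedge\omega_n^{n-1}}{\int_M\omega_n^n}\ ,
\]
where $\omega_n,\omega_m$ are the K\"ahler forms and $f\colon\B^n\to\B^m$ is any smooth $\rho$-equivariant map. The Milnor--Wood inequality states that $|i_\rho|\le1$. When $n\ge2$, equality forces $\rho$ to come from the standard embedding. After the local theorem of Goldman and Millson~\cite{GM}, this was proved by Corlette~\cite{Cor} for uniform lattices, and by Burger--Iozzi~\cite{BI} and Koziarz--Maubon~\cite{KM08} in general. Targets of higher rank are treated in~\cite{Poz,KM17}. Moraschini and Savini~\cite{MS} defined the Cartan invariant $i(\sigma)$ of a measurable cocycle as a multiplicative constant in bounded cohomology. They extended both the inequality and its equality case to this setting (see also~\cite{SS}).

These results describe what happens at the value $1$. We ask which values occur just below it. For a single uniform lattice, $i_\rho$ is a characteristic number divided by the volume. Thus $1$ is isolated, but the gap obtained in this way shrinks like $1/\Vol(M)$. For $n=1$ nothing better is true, since the invariants of surface group representations are dense in $[-1,1]$~\cite{Gol}. For cocycles there is no integrality to begin with.

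\subsection{A gap for the Cartan invariant}

A cocycle $\sigma\colon\Gamma\times X\to\PU(m,1)$ is \emph{square-integrable} if for every $\gamma\in\Gamma$ the distance by which $\sigma(\gamma,\cdot)$ moves the origin of $\B^m$ lies in $\mathrm L^2(X)$. Representations have this property. Our main result is the following.

\begin{introthm}\label{thm:gap}
For every $n\ge2$ there is a constant $\varepsilon_n>0$ with the following property. Let $\Gamma\le\PU(n,1)$ be a torsion-free lattice, uniform or not, let $X$ be an ergodic standard Borel probability $\Gamma$-space, and let $m\le2n-2$. If a square-integrable cocycle $\sigma\colon\Gamma\times X\to\PU(m,1)$ satisfies
\[
i(\sigma)>1-\varepsilon_n\ ,
\]
then $i(\sigma)=1$. Consequently $m\ge n$, and $\sigma$ is cohomologous to the standard lattice embedding, modulo a compact subgroup when $m>n$.
\end{introthm}

The constant depends neither on the lattice nor on the probability space. We know of no earlier gap of this kind, even for representations of uniform lattices with $m=n=2$.

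\begin{introcor}\label{cor:rep}
Let $n\ge2$ and $m\le2n-2$. Let $\rho$ be a representation of a torsion-free lattice $\Gamma\le\PU(n,1)$ into $\PU(m,1)$. Then either $|i_\rho|\le1-\varepsilon_n$, or there is a $\rho$-equivariant isometric embedding $\B^n\to\B^m$ which is holomorphic or antiholomorphic.
\end{introcor}

We also obtain a uniform form of the degree theorem which strengthens Mostow rigidity.

\begin{introcor}\label{cor:degree}
Let $M$ and $N$ be closed complex hyperbolic manifolds of complex dimension $n\ge2$. If a continuous map $F\colon M\to N$ satisfies
\[
|\deg F|\,\Vol(N)>(1-\varepsilon_n)\Vol(M)\ ,
\]
then $F$ is homotopic to a locally isometric covering.
\end{introcor}

These statements cannot be deduced from a superrigidity theorem. Indeed, there are surjective holomorphic maps between closed complex hyperbolic surfaces which are not coverings~\cite{Tol}, and their Cartan invariant lies strictly between $0$ and $1$. The real analogue of Corollary~\ref{cor:rep} is false in dimension three, where Dehn filling gives representations whose volumes tend to the maximum from below~\cite{Thu}.

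We do not settle the case $m\ge2n-1$, nor that of cocycles which are not square-integrable, and we do not compute $\varepsilon_n$. Some restriction on the target is necessary, because there is no gap for $m=\infty$ (Section~\ref{sec:remarks}).

\subsection{Stationary holomorphic maps}

Every cocycle of every lattice induces a cocycle of one fixed uniform lattice $\Lambda$. We replace the latter by a \emph{stationary map}, that is, a random map $f\colon\B^n\to\B^m$ whose law is $\Lambda$-invariant up to isometries of the target (Definition~\ref{def:stationary}). We write $\omega=\omega_n$, and we denote by $\Av$ the average of a top-degree form over $\Lambda\backslash\B^n$ and over the probability space, normalized by $\Av(\omega^n)=1$. The first step works for all $m$.

\begin{introprop}\label{prop:holomorphic}
Let $n\ge2$, and let $\sigma$ be a square-integrable $\PU(m,1)$-cocycle of a torsion-free lattice of $\PU(n,1)$ over an ergodic probability space. If $i(\sigma)>\frac{n+1}{2n}$, then there is an ergodic stationary holomorphic map $f\colon\B^n\to\B^m$ with $\Av(f^*\omega_m\wedge\omega^{n-1})=i(\sigma)$.
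\end{introprop}

The proof follows the harmonic map method of Siu and Sampson~\cite{Siu,Sam}, which was adapted to cocycles in~\cite{CZ,FH}. The second step is the core of the paper.

\begin{introthm}\label{thm:stationary}
For every $n\ge2$ there is $\delta_n>0$, independent of $\Lambda$, with the following property. Let $f\colon\B^n\to\B^m$ be an ergodic stationary holomorphic map with $m\le2n-2$. If $\Av(f^*\omega_m\wedge\omega^{n-1})>1-\delta_n$, then $f$ is almost surely an isometric embedding.
\end{introthm}

Here is the idea. The \emph{defect form} $T=\omega-f^*\omega_m$ is closed and semi-positive. Put $t_j=\Av(T^j\wedge\omega^{n-j})$, and let $\mathfrak p$ be the probability that $f$ contracts volume by a factor of at least two at a random point. We prove three inequalities,
\begin{equation}\label{eq:three}
t_{n-1}\le A_n\,\mathfrak p\ ,\qquad \mathfrak p\le B_n\,t_n\ ,\qquad t_n\le t_1\,t_{n-1}\ .
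\end{equation}
If $t_1$ is small, they force $t_n=0$, and this implies $T=0$.

The first inequality comes from Chern--Weil theory. Chern classes of the normal bundle were used by Cao and Mok~\cite{CM} to show that holomorphic \emph{immersions} between compact ball quotients are totally geodesic when $m\le2n-1$. We localize such a computation on the set where $f$ is far from being an isometric immersion. The second inequality rests on a local rigidity statement (Proposition~\ref{prop:local}), which we reduce to the linearity theorem of Faran and Huang~\cite{Far,Hua}. The third is a Khovanskii--Teissier inequality, and we adapt the analytic proof in~\cite{Gro}. The gap rigidity of Eyssidieux and Mok~\cite{EM} is of a different nature, since its hypothesis is a pointwise bound on the second fundamental form.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects the results that we quote and introduces stationary forms. In Section~\ref{sec:harmonic} we prove Proposition~\ref{prop:holomorphic}. Section~\ref{sec:defect} studies the defect form of a single holomorphic map. In Section~\ref{sec:gap} we prove~\eqref{eq:three} and deduce the remaining statements. Section~\ref{sec:remarks} discusses the hypotheses.

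\section{Preliminary definitions and results}\label{sec:prelim}

\subsection{Complex hyperbolic geometry}

Let $\B^n\subset\C^n$ be the unit ball, with origin $o$. We put $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$ and $\omega_n=-dd^c\log(1-|z|^2)$. The curvature of the corresponding Hermitian metric is
\begin{equation}\label{eq:curv}
R(u,\bar u,v,\bar v)=-|u|^2|v|^2-|\langle u,v\rangle|^2\ .
\end{equation}

For $p,q$ in the closed ball $\overline{\B}{}^m$, let $a(p,q)=\arg(1-\langle p,q\rangle)\in[-\pi/2,\pi/2]$, with $\arg0=0$. Then
\[
c_m(p,q,r)=a(p,q)+a(q,r)+a(r,p)
\]
is a bounded, alternating, $\PU(m,1)$-invariant Borel cocycle on $\overline\B{}^m$. On the sphere it is the Cartan cocycle, up to a non-zero factor independent of $m$. For $p\in\B^m$ consider the $1$-form
\[
\eta_p=d^c\log\frac{|1-\langle z,p\rangle|^2}{1-|z|^2}\ .
\]
We have $h^*\eta_{hp}=\eta_p$ for $h\in\PU(m,1)$, the hyperbolic norm of $\eta_p$ is uniformly bounded, and
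\begin{equation}\label{eq:eta}
d\eta_p=\omega_m\ ,\qquad \eta_p-\eta_q=d_z\,c_m(p,q,z)\ .
\end{equation}

We will use the Schwarz lemma in the following form.

\begin{lem}\label{lem:schwarz}
Let $f\colon\B^n\to\B^m$ be holomorphic.
\begin{enumerate}
\item We have $f^*\omega_m\le\omega_n$. The set $\mathcal K$ of such maps with $f(o)=o$ is compact in the $C^\infty_{\rm loc}$ topology.
\item Suppose that $df_z$ preserves the hyperbolic norm of a vector $v\ne0$. Then $f$ maps the disc $\B^n\cap(z+\C v)$ isometrically onto a complex geodesic. Moreover, there is $k\in\C$ such that on this disc
\[
f(z+sv)=f(z)+\frac{s}{1-ks}\,df_z(v)\ .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Ad 1.} If $f(o)=o$, then $|f(w)|\le|w|$. Both claims follow, by homogeneity and by Montel's theorem.

\emph{Ad 2.} Suppose first that $z=o$, $f(o)=o$ and $|v|=1$. Then $s\mapsto\langle f(sv),df_o(v)\rangle$ is a self-map of the disc which fixes $0$ with derivative $1$, so it is the identity. Since $|f(sv)|\le|s|$, we get $f(sv)=s\,df_o(v)$. The general case follows because automorphisms of balls are projective maps.
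\end{proof}

The next two theorems are the main external inputs.

\begin{thm}[Faran~\cite{Far}, Huang~{\cite[Theorem 1.1]{Hua}}]\label{thm:huang}
Let $2\le n\le m\le 2n-2$. A non-constant CR map of class $C^2$ from a connected open subset of $\partial\B^n$ to $\partial\B^m$ is the restriction of the map $z\mapsto(z,0)$, composed with automorphisms of the two balls.
\end{thm}

\begin{thm}[Siu~\cite{Siu}, Sampson~\cite{Sam}; see~{\cite[Chapter 6]{ABCKT}}]\label{thm:siu}
Let $n\ge2$ and let $f\colon\B^n\to\B^m$ be harmonic. Let $\phi_f$ be the real $(1,1)$-form associated to the Hermitian part of the pullback of the Riemannian metric. Then $dd^c\phi_f\wedge\omega_n^{n-2}\ge0$. If this form vanishes identically, then $f$ is pluriharmonic, and $df(T^{1,0}_z\B^n)$ is an abelian subspace of the complexified tangent space for every $z$.
\end{thm}

Here the tangent space of $\B^m$ is identified with the subspace $\mathfrak p$ of a Cartan decomposition of $\mathfrak{su}(m,1)$.

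\subsection{Measurable cocycles and the Cartan invariant}

All probability spaces are standard Borel, and all actions on them preserve the measure. A \emph{cocycle} is a measurable map $\sigma\colon\Gamma\times X\to\PU(m,1)$ such that $\sigma(\gamma\gamma',x)=\sigma(\gamma,\gamma'x)\sigma(\gamma',x)$ almost everywhere. The points $p_\gamma(x)=\sigma(\gamma^{-1},x)^{-1}o$ satisfy
\begin{equation}\label{eq:points}
p_{\gamma'\gamma}(\gamma'x)=\sigma(\gamma',x)\,p_\gamma(x)\ .
\end{equation}
Hence
\[
b_\sigma(\gamma_0,\gamma_1,\gamma_2)=\int_Xc_m\big(p_{\gamma_0}(x),p_{\gamma_1}(x),p_{\gamma_2}(x)\big)\,dx
\]
is a bounded $\Gamma$-invariant cocycle. The space $\mathrm H^2_{cb}(\PU(n,1);\R)$ is spanned by the class of the cocycle $b_0(g_0,g_1,g_2)=c_n(g_0o,g_1o,g_2o)$.

\begin{defn}[\cite{MS}]
Let $\Gamma\le\PU(n,1)$ be a lattice. The \emph{Cartan invariant} of $\sigma$ is the number $i(\sigma)$ defined by $\operatorname{trans}_\Gamma[b_\sigma]=i(\sigma)[b_0]$. Here $\operatorname{trans}_\Gamma\colon\mathrm H^2_b(\Gamma;\R)\to\mathrm H^2_{cb}(\PU(n,1);\R)$ is the transfer map, given by integration over $\Gamma\backslash\PU(n,1)$.
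\end{defn}

When $X$ is a point, this is the invariant $i_\rho$ of a representation. Composing with complex conjugation changes its sign.

\begin{thm}[{\cite[Theorem 5]{MS}}]\label{thm:MS}
Let $n\ge2$, let $\Gamma$ be torsion-free and let $X$ be ergodic. If $i(\sigma)=1$, then $m\ge n$ and $\sigma$ is cohomologous to the standard lattice embedding, modulo a compact subgroup when $m>n$.
\end{thm}

\subsection{Stationary forms}

\begin{setup}\label{setup:stat}
We fix the following data.
\begin{itemize}
\item A torsion-free uniform lattice $\Lambda\le\PU(n,1)$, where $n\ge2$. We put $M=\Lambda\backslash\B^n$ and $\omega=\omega_n$.
\item A smooth function $\chi\ge0$ on $\B^n$ with compact support, whose translates $\chi_\lambda=\chi\circ\lambda^{-1}$, $\lambda\in\Lambda$, sum to $1$.
\end{itemize}
\end{setup}

\begin{defn}\label{def:stationary}
Let $Z$ be a probability $\Lambda$-space. A \emph{stationary form} is a measurable family $(\varphi_\zeta)_{\zeta\in Z}$ of differential forms on $\B^n$ such that $\lambda^*\varphi_{\lambda\zeta}=\varphi_\zeta$. A \emph{stationary map} is a measurable family of smooth maps $f_\zeta\colon\B^n\to\B^m$ such that $f_{\lambda\zeta}\circ\lambda\in\PU(m,1)\circ f_\zeta$. It is \emph{ergodic} if $Z$ is ergodic.
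\end{defn}

We usually omit the index $\zeta$, and we write $\E$ for integration over $Z$. If $\varphi$ is a stationary form of top degree, then $\E\varphi$ descends to $M$ whenever it is defined. We put
\[
\Av(\varphi)=\frac{\int_M\E\varphi}{\int_M\omega^n}=\frac{\E\int_{\B^n}\chi\varphi}{\int_M\omega^n}\ .
\]
For a stationary function $u$ we put $\Av(u)=\Av(u\,\omega^n)$. A stationary form $\varphi$ of any degree is \emph{integrable} if $\Av(|\varphi|)<\infty$.

\begin{lem}\label{lem:stokes}
In the situation of Setup~\ref{setup:stat}, let $\varphi$ be a smooth integrable stationary form.
\begin{enumerate}
\item If $\varphi$ has degree $2n-1$ and $d\varphi$ is integrable, then $\Av(d\varphi)=0$.
\item If $\varphi$ is real of type $(n-1,n-1)$ and $dd^c\varphi$ is bounded below by an integrable stationary form, then $dd^c\varphi$ is integrable and $\Av(dd^c\varphi)=0$.
\end{enumerate}
\end{lem}

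\begin{proof}
\emph{Ad 1.} We have $\E\int\chi\,d\varphi=-\int d\chi\wedge\E\varphi$. This vanishes because $\E\varphi$ is $\Lambda$-invariant and $\sum_\lambda d\chi_\lambda=0$.

\emph{Ad 2.} In the same way, the random variable $\int\chi\,dd^c\varphi=\int dd^c\chi\wedge\varphi$ is integrable with mean zero. The lower bound allows us to apply Tonelli's theorem.
\end{proof}

\section{From measurable cocycles to stationary holomorphic maps}\label{sec:harmonic}

The goal of this section is to prove Proposition~\ref{prop:holomorphic}.

\begin{setup}\label{setup:cocycle}
In addition to Setup~\ref{setup:stat}, we fix:
\begin{itemize}
\item a torsion-free lattice $\Gamma\le G=\PU(n,1)$;
\item an ergodic probability $\Gamma$-space $X$;
\item a square-integrable cocycle $\sigma\colon\Gamma\times X\to\PU(m,1)$, where $m\ge1$.
\end{itemize}
\end{setup}

\subsection{Changing the lattice}

\begin{lem}\label{lem:induction}
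In the situation of Setup~\ref{setup:cocycle}, there are an ergodic probability $\Lambda$-space $Y$ and a square-integrable cocycle $\alpha\colon\Lambda\times Y\to\PU(m,1)$ such that $[b_\alpha]=i(\sigma)[b_0|_\Lambda]$ in $\mathrm H^2(\Lambda;\R)$.
\end{lem}

\begin{proof}
Let $F$ be a Borel fundamental domain for the left action of $\Gamma$ on $G$, and define $\pi\colon G\to\Gamma$ by $g\in\pi(g)F$. We normalize the Haar measure so that $F$ has measure one. Since $n\ge2$, a theorem of Shalom~\cite[Theorem 3.6]{Sha} allows us to choose $F$ so that, for every $h\in G$, the word length of $\pi(gh)$ is a square-integrable function of $g\in F$.

Let $Y=\Gamma\backslash(G\times X)\cong F\times X$. The action of $G$ on $Y$ by right translations is ergodic. By Moore's theorem~\cite[Section 2.2]{Zim}, so is its restriction to $\Lambda$. Explicitly, with $\gamma=\pi(g\lambda^{-1})$, we have $\lambda(g,x)=(\gamma^{-1}g\lambda^{-1},\gamma^{-1}x)$. We set
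\[
\alpha(\lambda,(g,x))=\sigma(\gamma^{-1},x)\ .
\]
This is a cocycle. By the cocycle identity, the $\mathrm L^2$-norm of $d(o,\sigma(\gamma,\cdot)o)$ is at most a constant times the word length of $\gamma$. Hence $\alpha$ is square-integrable.

Finally, $\operatorname{trans}_\Gamma[b_\sigma]$ is represented by the continuous cocycle
\[
(g_0,g_1,g_2)\longmapsto\int_Fb_\sigma\big(\pi(gg_0),\pi(gg_1),\pi(gg_2)\big)\,dg\ ,
\]
whose restriction to $\Lambda$ is $b_\alpha$.
\end{proof}

From now on $p_\lambda=p_\lambda(y)$ denotes the point $\alpha(\lambda^{-1},y)^{-1}o$. We call a stationary map $f$ over $Z$ \emph{$\alpha$-equivariant} if there is a measure-preserving $\Lambda$-map $Z\to Y$, $\zeta\mapsto y$, such that $f_{\lambda\zeta}\circ\lambda=\alpha(\lambda,y)\circ f_\zeta$.

\begin{lem}\label{lem:derham}
If $f$ is $\alpha$-equivariant and $\Av(|df|^2)<\infty$, then $\Av(f^*\omega_m\wedge\omega^{n-1})=i(\sigma)$. Moreover, if $b_\alpha$ is a coboundary, then $i(\sigma)=0$.
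\end{lem}

\begin{proof}
For a function $b$ on $\Lambda^3$, let
\[
W(b)=\sum b(\lambda_0,\lambda_1,\lambda_2)\,\chi_{\lambda_0}\,d\chi_{\lambda_1}\wedge d\chi_{\lambda_2}\ .
\]
If $b$ is the coboundary of an invariant cochain, then $W(b)$ is an exact form on $M$. By~\eqref{eq:points}, the $1$-form
\[
\theta=\sum_\lambda\chi_\lambda f^*\eta_{p_\lambda}+\sum_{\lambda,\lambda'}\chi_{\lambda'}\,c_m(p_\lambda,p_{\lambda'},f)\,d\chi_\lambda
\]
is stationary. It is integrable, since $|\theta|\le C(1+|df|)$. Using~\eqref{eq:eta} and $\sum d\chi_\lambda=0$, we compute
\[
f^*\omega_m-d\theta=\sum_{\lambda,\lambda'}c_m(p_\lambda,p_{\lambda'},f)\,d\chi_\lambda\wedge d\chi_{\lambda'}=W\big(c_m(p_{\lambda_0},p_{\lambda_1},p_{\lambda_2})\big)\ .
\]
The second equality is the cocycle identity. Lemma~\ref{lem:stokes} now gives
\[
\Av(f^*\omega_m\wedge\omega^{n-1})=\Av(W(b_\alpha)\wedge\omega^{n-1})\ .
\]
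The same computation for the identity map of $\B^n$ gives $\Av(W(b_0|_\Lambda)\wedge\omega^{n-1})=1$. Both claims follow from Lemma~\ref{lem:induction}.
\end{proof}

\subsection{Harmonic maps}

Results of the following type are well known~\cite{CZ,FH}. We give a proof in the form that we need, which allows an extension of the probability space.

\begin{prop}\label{prop:harmonic}
In the situation of Setup~\ref{setup:cocycle}, suppose that $i(\sigma)\neq0$. Then there is an ergodic $\alpha$-equivariant stationary map $f$ which is harmonic and satisfies $\Av(|df|^2)<\infty$.
\end{prop}

\begin{proof}
Let $\mathcal W$ be the Polish space $\mathrm L^2_{\rm loc}(\B^n,\B^m)$. We use the Sobolev theory of~\cite[Sections 1 and 2]{KS}. The group $\Lambda$ acts on $Y\times\mathcal W$ by
\[
\lambda(y,f)=(\lambda y,\alpha(\lambda,y)\circ f\circ\lambda^{-1})\ .
\]
Let $\mathcal P$ be the set of invariant probability measures on $Y\times\mathcal W$ whose first marginal is the measure of $Y$. For $\nu\in\mathcal P$ put
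\[
\mathcal E(\nu)=\int\Big(\int_{\B^n}\chi\,|df|^2\Big)\,d\nu\in[0,\infty]\ .
\]
The inner integral is declared infinite unless $f$ is locally $W^{1,2}$ on $\{\chi>0\}$. It is a lower semicontinuous function on $\mathcal W$. By invariance, the mean energy of $f$ on a ball $K$ is at most $C_K\,\mathcal E(\nu)$.

\emph{Step 1: $\mathcal E$ is not identically infinite.} Let $f_y(z)$ be the barycenter of the measure $\sum_\lambda\chi_\lambda(z)\delta_{p_\lambda(y)}$. By~\eqref{eq:points}, the law of $(y,f_y)$ belongs to $\mathcal P$. The barycenter is $1$-Lipschitz for the Wasserstein distance~\cite[Theorem 6.3]{Stu}. So on the support of $\chi$ we have $|df_y|\le C\max_\lambda d(o,p_\lambda(y))$, where $\lambda$ ranges over a finite set. This function is square-integrable.

\emph{Step 2: $\mathcal E$ attains its infimum.} We use convergence of Young measures, which is tested on bounded functions that are measurable in $y$ and continuous in the other variable. A sequence with fixed first marginal and tight second marginals has a convergent subsequence~\cite{CRV}.

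Let $(\nu_j)$ be a minimizing sequence. Let $\bary(f)$ be the barycenter of the image under $f$ of the normalized volume of a fixed ball $K_0$. For every ball $K\supset K_0$, the Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\int_Kd(f,\bary(f))^2\le C_K\int_K|df|^2\ .
\end{equation}
In particular, for fixed $\lambda$, the distance between $\bary(f)$ and $\bary(f\circ\lambda^{-1})$ is bounded in $\mathrm L^2(\nu_j)$, uniformly in $j$.

After passing to a subsequence, the laws of $(y,\bary(f))$ converge to a measure $\vartheta$ on $Y\times\overline\B{}^m$. Under $\nu_j$, the pair $(\lambda y,\alpha(\lambda,y)\bary(f\circ\lambda^{-1}))$ has the same law as $(y,\bary(f))$. Two sequences at bounded hyperbolic distance have the same limits on the sphere. Hence the restriction of $\vartheta$ to $Y\times\partial\B^m$ is invariant under $(y,\xi)\mapsto(\lambda y,\alpha(\lambda,y)\xi)$.

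Suppose that this restriction is non-zero. Since $Y$ is ergodic, we can disintegrate and normalize it to obtain probability measures $\vartheta_y$ on the sphere with $\vartheta_{\lambda y}=\alpha(\lambda,y)_*\vartheta_y$. Then $b_\alpha$ is the coboundary of the invariant cochain
\[
(\lambda_0,\lambda_1)\longmapsto\int_Y\int c_m\big(\xi,p_{\lambda_0}(y),p_{\lambda_1}(y)\big)\,d\vartheta_y(\xi)\,dy\ .
\]
By Lemma~\ref{lem:derham}, this contradicts $i(\sigma)\ne0$.

Therefore the laws of $\bary(f)$ are tight in $\B^m$. By~\eqref{eq:poincare} and Rellich's theorem, the laws of $f$ are tight in $\mathcal W$. Let $\nu$ be a limit of a subsequence of $(\nu_j)$. It is invariant, because the action is continuous in $f$ for fixed $y$. It minimizes $\mathcal E$ by lower semicontinuity.

\emph{Step 3: $\nu$-almost every $f$ is harmonic.} Let $U$ be a ball whose $\Lambda$-translates have disjoint closures. Define $\hat f$ by replacing $f$, on each translate of $U$, with the unique energy minimizer having the same trace~\cite[Theorem 2.2]{KS}. By uniqueness, the map $(y,f)\mapsto(y,\hat f)$ is measurable and equivariant. So it sends $\nu$ to some $\hat\nu\in\mathcal P$, and
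\[
0\le\mathcal E(\hat\nu)-\mathcal E(\nu)=\int\Big(\int_U|d\hat f|^2-\int_U|df|^2\Big)\,d\nu\ .
\]
Thus $f=\hat f$ on $U$ almost surely. Countably many such balls cover $\B^n$. Minimizers are locally Lipschitz~\cite[Theorem 2.4.6]{KS}, hence smooth, and so $f$ is almost surely a smooth harmonic map.

Finally, almost every ergodic component of $\nu$ has finite energy and is supported on harmonic maps. It also lies in $\mathcal P$, because $Y$ is ergodic. We take for $Z$ the space $Y\times\mathcal W$ endowed with such a component.
\end{proof}

\subsection{Holomorphicity}

\begin{restate}{Proposition~\ref{prop:holomorphic}}
In the situation of Setup~\ref{setup:cocycle}, suppose that $i(\sigma)>\frac{n+1}{2n}$. Then there is an ergodic stationary holomorphic map $f$ with $\Av(f^*\omega_m\wedge\omega^{n-1})=i(\sigma)$.
\end{restate}

\begin{proof}
Let $f$ be given by Proposition~\ref{prop:harmonic}. By Lemma~\ref{lem:derham}, we only have to show that $f$ is holomorphic. The form $\phi_f\wedge\omega^{n-2}$ of Theorem~\ref{thm:siu} is stationary and integrable. By Lemma~\ref{lem:stokes}, the non-negative form $dd^c\phi_f\wedge\omega^{n-2}$ has average zero. So almost surely $f$ is pluriharmonic and $df(T^{1,0}\B^n)$ is abelian.

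In a unitary frame $\partial_1,\dots,\partial_n$, let $\beta_j$ and $\gamma_j$ be the $(1,0)$-parts of $df(\partial_j)$ and $df(\bar\partial_j)$. Put $e'=\sum|\beta_j|^2$ and $e''=\sum|\gamma_j|^2$. Then $f^*\omega_m\wedge\omega^{n-1}=\frac1n(e'-e'')\,\omega^n$, so that
\begin{equation}\label{eq:energy}
\Av(e'-e'')=n\,i(\sigma)\ .
\end{equation}

The vector $df(\partial_j)$ is a block matrix whose off-diagonal blocks are the column $\beta_j$ and the row $\gamma_j^*$. Commutativity gives $\beta_j\gamma_k^*=\beta_k\gamma_j^*$ for all $j,k$. If two of the $\beta_j$ are linearly independent at a point, these relations force all the $\gamma_k$ to vanish there. Harmonic maps between balls are real-analytic. So either $f$ is holomorphic, or $\beta=(\beta_j)$ has rank at most one everywhere. By ergodicity, it suffices to exclude that the second alternative holds almost surely.

Assume that it does. Pluriharmonicity means that the section $\beta$ of $\Omega^{1,0}\otimes f^*T^{1,0}\B^m$ satisfies $\nabla^{0,1}\beta=0$. Let $\Box$ be the trace of the complex Hessian. By~\eqref{eq:curv}, the Bochner formula reads
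\begin{align*}
\Box e'=|\nabla\beta|^2-(n+1)e'&+\sum_{j,k}\big(|\beta_j|^2|\beta_k|^2+|\langle\beta_j,\beta_k\rangle|^2\big)\\
&-\sum_{j,k}\big(|\gamma_j|^2|\beta_k|^2+|\langle\gamma_j,\beta_k\rangle|^2\big)\ .
\end{align*}
Since $\beta$ has rank at most one, the first sum equals $2e'^2$. The second sum is at most $2e'e''$. Moreover, $|\partial e'|^2\le e'|\nabla\beta|^2$. Hence for $\delta>0$ we have
\[
\Box\log(e'+\delta)\ge\frac{e'}{e'+\delta}\,\big(2(e'-e'')-(n+1)\big)\ .
\]
We apply Lemma~\ref{lem:stokes} to $\log(e'+\delta)\,\omega^{n-1}$ and let $\delta\to0$. This shows that the restriction of $2(e'-e'')-(n+1)$ to $\{e'>0\}$ has non-positive average. On $\{e'=0\}$ this function is negative. By~\eqref{eq:energy} we get $2n\,i(\sigma)\le n+1$, a contradiction.
\end{proof}

\section{The defect form of a holomorphic map}\label{sec:defect}

This section involves no lattice and no probability space.

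\begin{setup}\label{setup:defect}
Let $n\ge2$ and $m=2n-2$. For a holomorphic map $f\colon\B^n\to\B^m$ we consider:
\begin{itemize}
\item the \emph{defect form} $T_f=\omega-f^*\omega_m$, which is closed and satisfies $0\le T_f\le\omega$;
\item the \emph{Jacobian} $J_f\colon\B^n\to[0,1]$, defined by $(f^*\omega_m)^n=J_f\,\omega^n$.
\end{itemize}
\end{setup}

\subsection{Maps with degenerate defect}

\begin{prop}\label{prop:local}
In the situation of Setup~\ref{setup:defect}, if $T_f^n$ vanishes identically, then so does $T_f$.
\end{prop}

\begin{proof}
By hypothesis, $T_f$ has a non-zero kernel at every point. By Lemma~\ref{lem:schwarz}, every point of $\B^n$ then lies on a complex geodesic which $f$ maps isometrically. We call such geodesics \emph{extremal}.

\emph{Step 1: $f$ extends holomorphically across some point of the sphere.} Let $z_0$ be a point where the rank of the real-analytic form $T_f$ is maximal. Near $z_0$ we can choose a real-analytic vector field $v(z)\in\C^n\setminus\{0\}$ in the kernel of $T_f$. By Lemma~\ref{lem:schwarz}, there is a function $k(z)$ such that
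\begin{equation}\label{eq:lines}
\big(1-k(z)s\big)\big(f(z+sv(z))-f(z)\big)=s\,df_z(v(z))
\end{equation}
for $z$ near $z_0$ and small $s$. The function $k$ is real-analytic, because $d^2f_z(v,v)=2k\,df_z(v)$ and $df_z(v)\neq0$.

Write $v(z)=V(z,\bar z)$ and $k(z)=K(z,\bar z)$, with $V$ and $K$ holomorphic near $(z_0,\bar z_0)$. If we replace $\bar z$ by an independent variable $w$, both sides of~\eqref{eq:lines} become holomorphic in $(z,w,s)$. They agree for $w=\bar z$, hence identically. We now freeze $w=\bar z_0$. This shows that~\eqref{eq:lines} also holds for the \emph{holomorphic} data
\[
v_0(z)=V(z,\bar z_0)\ ,\qquad k_0(z)=K(z,\bar z_0)\ .
\]
For each $z$ near $z_0$, analytic continuation in $s$ extends this identity to the whole disc $D_z=\{s: z+sv_0(z)\in\B^n\}$.

The polynomial $(1-k_0(z_0)s)\det(I+s\,(dv_0)_{z_0})$ takes the value $1$ at $s=0$. So we can choose $s_1\in\partial D_{z_0}$ where it does not vanish. Then $z\mapsto z+s_1v_0(z)$ is a biholomorphism from a neighbourhood of $z_0$ onto a neighbourhood $U$ of a point of $\partial\B^n$. The formula
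\[
\tilde f\big(z+s_1v_0(z)\big)=f(z)+\frac{s_1}{1-k_0(z)s_1}\,df_z(v_0(z))
\]
defines a holomorphic map on $U$, after shrinking $U$. It agrees with $f$ on $U\cap\B^n$.

\emph{Step 2: $\tilde f$ maps $U\cap\partial\B^n$ to $\partial\B^m$.} Let $q\in U\cap\partial\B^n$, and let $z_j\in\B^n$ tend to $q$. An extremal geodesic through $z_j$ is a Euclidean disc. If $R$ is its radius and $r$ is the distance from $z_j$ to its centre, then
\[
(R-r)^2\le R^2-r^2=1-|z_j|^2\ .
\]
So its boundary contains a point $q_j$ with $|q_j-z_j|^2\le1-|z_j|^2$, and thus $q_j\to q$. The map $f$ is proper on this disc. Hence $|\tilde f(q_j)|=1$ for large $j$, and therefore $|\tilde f(q)|=1$.

The map $f$ is not constant, so neither is the restriction of $\tilde f$ to an open piece of the sphere. By Theorem~\ref{thm:huang} and the identity principle, $f$ is equivalent to $z\mapsto(z,0)$ under automorphisms. In particular $T_f=0$.
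\end{proof}

By compactness, this statement becomes quantitative. Let $B(z)$ denote the hyperbolic ball of radius one around $z$.

\begin{lem}\label{lem:mass}
In the situation of Setup~\ref{setup:defect}, there is $a_n>0$ such that
\[
J_f(z)\le\tfrac12\quad\Longrightarrow\quad\int_{B(z)}T_f^n\ge a_n\ .
\]
\end{lem}

\begin{proof}
We may assume that $z=o$ and $f\in\mathcal K$. The integral is a continuous function on the compact set $\{f\in\mathcal K: J_f(o)\le\frac12\}$. If it vanished at some $f$, then $T_f^n$ would vanish on $B(o)$, and hence everywhere by analyticity. Proposition~\ref{prop:local} would then give $J_f=1$.
\end{proof}

\subsection{Localizing a Chern form}

\begin{lem}\label{lem:chern}
In the situation of Setup~\ref{setup:defect}, one can assign to every $f$ smooth real forms $\Pi_f$ and $\Psi_f$ on $\B^n$ with the following properties.
\begin{enumerate}
\item We have $T_f^{n-1}=\Pi_f+d\Psi_f$, and $\Pi_f$ vanishes on $\{J_f>\frac12\}$.
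\item For $g\in\PU(n,1)$ and $h\in\PU(m,1)$ we have $\Pi_{hfg}=g^*\Pi_f$ and $\Psi_{hfg}=g^*\Psi_f$. The forms depend continuously on $f$, and their norms are bounded by a constant depending only on $n$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Ad 1.} Let $L_n$ be the tautological line bundle on $\B^n\subset\mathbb P^n$, in which the section $(z,1)$ has squared norm $1-|z|^2$. Its Chern form is $x=\omega/2\pi$. By~\eqref{eq:curv}, the curvature of $T\B^n\otimes L_n$ is $-|\langle u,v\rangle|^2$. Taking traces of its powers, we obtain the identity of differential forms
\[
\ch(T\B^n\otimes L_n)=n+1-e^{x}\ .
\]
The same holds on $\B^m$. Put $x'=f^*\omega_m/2\pi$ and $t=x-x'=T_f/2\pi$. Consider the Hermitian holomorphic bundles
\[
E=T\B^n\otimes f^*L_m\ ,\qquad F=f^*(T\B^m\otimes L_m)\ ,
\]
with their Chern connections $\nabla^E$ and $\nabla^F$. We have
\[
\ch(E)=(n+1-e^x)\,e^{x'-x}=(n+1)e^{-t}-e^{x'}\ ,\qquad \ch(F)=m+1-e^{x'}\ .
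\]
Hence $\ch(F)-\ch(E)=m+1-(n+1)e^{-t}$. In terms of total Chern forms, this says that
\begin{equation}\label{eq:chern}
c(\nabla^F)\,c(\nabla^E)^{-1}=(1-t)^{-(n+1)}\ .
\end{equation}
The component of degree $2(n-1)$ of the right-hand side is $\binom{2n-1}{n-1}t^{n-1}$.

On the open set $\{J_f>0\}$, the bundle map $df\colon E\to F$ is injective. The orthogonal complement $Q$ of its image has rank $m-n=n-2$. Let $\nabla^Q$ be the orthogonal projection of $\nabla^F$ to $Q$, and let $\nabla^{\rm s}=\nabla^E\oplus\nabla^Q$ on $F\cong E\oplus Q$. Fix a smooth function $\psi$ which equals $0$ on $[0,\frac14]$ and $1$ on $[\frac12,1]$. Then
\[
\nabla'=\nabla^F+\psi(J_f)\,(\nabla^{\rm s}-\nabla^F)
\]
is a smooth connection on $F$ over the whole ball. On $\{J_f>\frac12\}$ we have $c(\nabla')\,c(\nabla^E)^{-1}=c(\nabla^Q)$. This form has no component of degree $2(n-1)$, because $Q$ has rank $n-2$.

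The transgression formula along the segment from $\nabla'$ to $\nabla^F$ provides a canonical form $\Theta$ with $c(\nabla^F)=c(\nabla')+d\Theta$. Multiply this equality by the closed form $c(\nabla^E)^{-1}$ and use~\eqref{eq:chern}:
\[
(1-t)^{-(n+1)}=c(\nabla')\,c(\nabla^E)^{-1}+d\big(\Theta\, c(\nabla^E)^{-1}\big)\ .
\]
Taking real parts in degree $2(n-1)$ and dividing by a constant, we obtain $\Pi_f$ and $\Psi_f$.

\emph{Ad 2.} Automorphisms of the balls lift to isomorphisms of all the Hermitian holomorphic bundles involved. This gives the equivariance. The values of $\Pi_f$ and $\Psi_f$ at a point are continuous functions of a finite jet of $f$. They are therefore bounded at $o$ as $f$ ranges over the compact set $\mathcal K$. By equivariance, the same bound holds at all points and for all $f$.
\end{proof}

\section{The gap}\label{sec:gap}

\begin{setup}\label{setup:gap}
In the situation of Setup~\ref{setup:stat}, let $f\colon\B^n\to\B^{2n-2}$ be an ergodic stationary holomorphic map over $Z$. We put
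\[
T=T_f\ ,\qquad t_j=\Av(T^j\wedge\omega^{n-j})\ ,\qquad\mathfrak p=\Av\big(\mathbf 1_{\{J_f\le1/2\}}\big)\ .
\]
\end{setup}

By Lemma~\ref{lem:schwarz}, each covariant derivative of $T$ is uniformly bounded.

\subsection{A Khovanskii--Teissier inequality}

\begin{lem}\label{lem:KT}
In the situation of Setup~\ref{setup:gap}, we have $t_n\le t_1t_{n-1}$.
\end{lem}

\begin{proof}
Fix $\delta>0$. Put $S=T+\delta\omega$ and $s_j=\Av(S^j\wedge\omega^{n-j})>0$. We will show that
\begin{equation}\label{eq:logconcave}
s_{j+1}\,s_{j-1}\le s_j^2\qquad(1\le j\le n-1)\ .
\end{equation}
Since $s_0=1$, this gives $s_n/s_{n-1}\le s_1$, and the lemma follows by letting $\delta\to0$.

Put $\Omega=S^{j-1}\wedge\omega^{n-j-1}$ and $\mu=\omega^2\wedge\Omega$. For a real $(1,1)$-form $\beta$, define the function $\tr\beta$ by $\beta\wedge\omega\wedge\Omega=(\tr\beta)\,\mu$. Alexandrov's inequality for mixed discriminants (see~\cite{Gro}) states that, pointwise,
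\begin{equation}\label{eq:alex}
\beta^2\wedge\Omega\le(\tr\beta)^2\,\mu\ .
\end{equation}
The operator $Pu=\tr(dd^cu)$ is uniformly elliptic, and its coefficients are bounded together with their derivatives. The stationary function $w=\tr S-s_j/s_{j-1}$ has the same boundedness property, and $\Av(w\mu)=0$.

For $r>0$ and $\zeta\in Z$, the equation
\[
ru-Pu=w
\]
has a unique bounded solution on $\B^n$. Uniqueness follows from the maximum principle, using the proper function $-\log(1-|z|^2)$, on which $P$ takes the value $1$. The solution is the limit of the solutions with zero boundary values on an exhaustion by balls, which are bounded by $\|w\|_\infty/r$. So it is measurable in $\zeta$, and it is stationary by uniqueness. By the Schauder estimates, each of its derivatives is bounded.

Put $w_r=ru$ and $\beta=S-(s_j/s_{j-1})\,\omega+dd^cu$. Then $\tr\beta=w_r$. The forms $S$ and $\Omega$ are closed, so by Lemma~\ref{lem:stokes} the term $dd^cu$ does not contribute to $\Av(\beta^2\wedge\Omega)$. With~\eqref{eq:alex} we obtain
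\begin{equation}\label{eq:almost}
s_{j+1}-\frac{s_j^2}{s_{j-1}}=\Av(\beta^2\wedge\Omega)\le\Av(w_r^2\,\mu)\ .
\end{equation}

It remains to show that the right-hand side tends to $0$ with $r$. We average the equation $ru-Pu=w$ against $\mu$ and against $w_r\mu$. By Lemma~\ref{lem:stokes}, this gives $\Av(w_r\mu)=0$ and
\begin{equation}\label{eq:resolvent}
\Av(w_r^2\,\mu)+\frac1r\Av(dw_r\wedge d^cw_r\wedge\omega\wedge\Omega)=\Av(w\,w_r\,\mu)\ .
\end{equation}
Since $|w_r|\le\|w\|_\infty$, it follows that $\Av(|dw_r|^2)=O(r)$. Consider a weak-$*$ limit of the $w_r$ in $\mathrm L^\infty(Z\times\B^n)$ as $r\to0$. It is stationary, and its differential along $\B^n$ vanishes. So it is a $\Lambda$-invariant function on $Z$, which is constant by ergodicity. This constant is zero, because $\Av(w_r\mu)=0$. Thus $w_r\to0$ weakly, and~\eqref{eq:resolvent} gives $\Av(w_r^2\mu)\le\Av(w\,w_r\,\mu)\to0$. Now~\eqref{eq:almost} implies~\eqref{eq:logconcave}.
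\end{proof}

\subsection{Proofs of the main results}

\begin{restate}{Theorem~\ref{thm:stationary}}
There is $\delta_n>0$, depending only on $n\ge2$, such that every ergodic stationary holomorphic map $f\colon\B^n\to\B^m$ with $m\le2n-2$ and $\Av(f^*\omega_m\wedge\omega^{n-1})>1-\delta_n$ is almost surely an isometric embedding.
\end{restate}

\begin{proof}
Automorphisms of $\B^m$ extend to $\B^{2n-2}$. After composing $f$ with the inclusion, we may therefore assume that we are in the situation of Setup~\ref{setup:gap}. Note that $t_1=1-\Av(f^*\omega_m\wedge\omega^{n-1})$.

The forms $\Pi_f$ and $\Psi_f$ of Lemma~\ref{lem:chern} are stationary and bounded, and so is $d\Psi_f$. Lemma~\ref{lem:stokes} gives $t_{n-1}=\Av(\Pi_f\wedge\omega)$. Since $\Pi_f$ vanishes on $\{J_f>\frac12\}$, there is a constant $A_n>0$, depending only on $n$, such that
\[
t_{n-1}\le A_n\,\mathfrak p\ .
\]

By Lemma~\ref{lem:mass}, at every point $z$ we have $a_n\mathbf 1_{\{J_f\le1/2\}}(z)\le\int_{B(z)}T^n$. We take expectations and integrate over $M$. The relation $z'\in B(z)$ is symmetric and $\Lambda$-invariant, so Fubini's theorem gives
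\[
\mathfrak p\le B_n\,t_n\ ,\qquad\text{where }B_n=\frac1{a_n}\int_{B(o)}\omega^n\ .
\]

Together with Lemma~\ref{lem:KT}, this proves~\eqref{eq:three}. Hence
\[
t_n\le t_1t_{n-1}\le A_nB_n\,t_1\,t_n\ .
\]
Put $\delta_n=1/(A_nB_n)$. If $t_1<\delta_n$, then $t_n=0$. As $T^n$ is non-negative and continuous, it vanishes identically almost surely. By Proposition~\ref{prop:local}, so does $T$. The proof of that proposition shows that $f$ is then an isometric embedding.
\end{proof}

From now on we put $\varepsilon_n=\min\{\delta_n,\frac{n-1}{2n}\}$.

\begin{restate}{Theorem~\ref{thm:gap}}
In the situation of Setup~\ref{setup:cocycle}, suppose that $m\le2n-2$ and $i(\sigma)>1-\varepsilon_n$. Then $i(\sigma)=1$. Consequently $m\ge n$, and $\sigma$ is cohomologous to the standard lattice embedding, modulo a compact subgroup when $m>n$.
\end{restate}

\begin{proof}
We have $i(\sigma)>\frac{n+1}{2n}$, so Proposition~\ref{prop:holomorphic} provides an ergodic stationary holomorphic map $f$ with $\Av(f^*\omega_m\wedge\omega^{n-1})=i(\sigma)$. By Theorem~\ref{thm:stationary}, $f^*\omega_m=\omega$ almost surely. Hence $i(\sigma)=1$. The last assertion is Theorem~\ref{thm:MS}.
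\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rep}]
After composing $\rho$ with complex conjugation if necessary, we have $i_\rho\ge0$. If $i_\rho>1-\varepsilon_n$, then Theorem~\ref{thm:gap}, applied to the one-point space, gives $i_\rho=1$. For $n\ge2$, such a representation admits an equivariant holomorphic isometric embedding $\B^n\to\B^m$~\cite{Cor,BI,KM08}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
By the theorem of Eells and Sampson~\cite{ES}, we may assume that $F$ is harmonic. Its degree is non-zero, so it has real rank $2n\ge4$ at some point. By Siu's theorem~\cite{Siu}, it is holomorphic or antiholomorphic. After conjugating the complex structure of $N$, we may assume that it is holomorphic.

A lift $f\colon\B^n\to\B^n$ of $F$ is a stationary map for $\Lambda=\pi_1(M)$ over the one-point space. The eigenvalues of $f^*\omega$ with respect to $\omega$ lie in $[0,1]$, so their product is at most their mean. Therefore
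\[
\Av(f^*\omega\wedge\omega^{n-1})\ge\Av(J_f)=\frac{|\deg F|\,\Vol(N)}{\Vol(M)}>1-\varepsilon_n\ .
\]
Since $n\le2n-2$, Theorem~\ref{thm:stationary} shows that $f$ is an isometry.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The bound $m\le2n-2$ enters twice, for unrelated reasons. In Lemma~\ref{lem:chern} it makes the rank of the normal bundle smaller than $n-1$. In Proposition~\ref{prop:local} it is the range of the linearity theorem, and there it is sharp. Indeed, the Whitney map
\[
f(z)=(z_1,\dots,z_{n-1},\,z_nz_1,\dots,z_nz_n)\in\B^{2n-1}
\]
has $T_f=dd^c\log(1+|z_n|^2)$, which has rank one. We do not know whether Theorem~\ref{thm:gap} holds for each finite $m\ge2n-1$, with a constant depending on $m$.

For infinite-dimensional targets there is no gap. If $0<\tau<1$, the Taylor coefficients of $1-(1-x)^\tau$ are non-negative. So there is a holomorphic map $f$ from $\B^n$ to the unit ball of a Hilbert space with $1-\langle f(z),f(w)\rangle=(1-\langle z,w\rangle)^\tau$. It is equivariant for one of the representations $\PU(n,1)\to\PU(\infty,1)$ constructed by Monod~\cite{Mon}, and it pulls back the K\"ahler form to $\tau\omega$.

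Square-integrability is used only to produce a harmonic map of finite energy. The equality case in~\cite{MS} needs no such hypothesis, and it would be interesting to know whether the gap needs it.

Finally, the constant $a_n$ in Lemma~\ref{lem:mass} comes from a compactness argument. An explicit value of $a_n$ would make $\varepsilon_n$ explicit. The maps studied in~\cite{Tol} give upper bounds for the optimal value of $\varepsilon_2$.

\begin{thebibliography}{ABCKT}

\bibitem[ABCKT]{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick and D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem[BI]{BI} M. Burger and A. Iozzi, \emph{A measurable Cartan theorem and applications to deformation rigidity in complex hyperbolic geometry}, Pure Appl. Math. Q. 4 (2008).

\bibitem[CM]{CM} H.-D. Cao and N. Mok, \emph{Holomorphic immersions between compact hyperbolic space forms}, Invent. Math. 100 (1990).

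\bibitem[CRV]{CRV} C. Castaing, P. Raynaud de Fitte and M. Valadier, \emph{Young measures on topological spaces}, Kluwer, 2004.

\bibitem[Cor]{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[CZ]{CZ} K. Corlette and R. J. Zimmer, \emph{Superrigidity for cocycles and hyperbolic geometry}, Internat. J. Math. 5 (1994).

\bibitem[ES]{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem[EM]{EM} P. Eyssidieux and N. Mok, \emph{On the validity or failure of gap rigidity for certain pairs of bounded symmetric domains}, Asian J. Math. 8 (2004).

\bibitem[Far]{Far} J. J. Faran, \emph{The linearity of proper holomorphic maps between balls in the low codimension case}, J. Differential Geom. 24 (1986).

\bibitem[FH]{FH} D. Fisher and T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets}, Int. Math. Res. Not. (2006).

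\bibitem[Gol]{Gol} W. M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem[GM]{GM} W. M. Goldman and J. J. Millson, \emph{Local rigidity of discrete groups acting on complex hyperbolic space}, Invent. Math. 88 (1987).

\bibitem[Gro]{Gro} M. Gromov, \emph{Convex sets and K\"ahler manifolds}, in: Advances in differential geometry and topology, World Scientific, 1990.

\bibitem[Hua]{Hua} X. Huang, \emph{On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions}, J. Differential Geom. 51 (1999).

\bibitem[KS]{KS} N. J. Korevaar and R. M. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem[KM08]{KM08} V. Koziarz and J. Maubon, \emph{Harmonic maps and representations of non-uniform lattices of $\PU(m,1)$}, Ann. Inst. Fourier 58 (2008).

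\bibitem[KM17]{KM17} V. Koziarz and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. 185 (2017).

\bibitem[Mon]{Mon} N. Monod, \emph{Notes on functions of hyperbolic type}, Bull. Belg. Math. Soc. Simon Stevin 27 (2020).

\bibitem[MS]{MS} M. Moraschini and A. Savini, \emph{Multiplicative constants and maximal measurable cocycles in bounded cohomology}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[Poz]{Poz} M. B. Pozzetti, \emph{Maximal representations of complex hyperbolic lattices into $\mathrm{SU}(m,n)$}, Geom. Funct. Anal. 25 (2015).

\bibitem[Sam]{Sam} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49, Amer. Math. Soc., 1986.

\bibitem[SS]{SS} F. Sarti and A. Savini, \emph{Superrigidity of maximal measurable cocycles of complex hyperbolic lattices}, Math. Z. 300 (2022).

\bibitem[Sha]{Sha} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. 152 (2000).

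\bibitem[Siu]{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem[Stu]{Stu} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338, Amer. Math. Soc., 2003.

\bibitem[Thu]{Thu} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Tol]{Tol} D. Toledo, \emph{Maps between complex hyperbolic surfaces}, Geom. Dedicata 97 (2003).

\bibitem[Zim]{Zim} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
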